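\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\Aff}{\mathcal{A}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\lin}{\mathrm{lin}}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{The full range of mixed norm Strichartz-type estimates for finite type hypersurfaces in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
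\maketitle

\begin{abstract}
L.~Palle found necessary conditions for mixed norm $L^p-L^2$ Fourier restriction to a finite type hypersurface in $\R^3$. He showed that they are sufficient, up to one endpoint, in the adapted case and for analytic surfaces of linear height below two. We prove this for every smooth hypersurface of finite type, whatever its linear height. In particular, the restriction theorem of I.A.~Ikromov and D.~M\"uller holds, endpoint included, without their Condition~(R). Both results are deduced from sharp fixed time $L^{r'}-L^r$ decay estimates, which we obtain for all $2\le r<\infty$.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $S\subset\R^3$ be a smooth hypersurface and let $\mu$ be a smooth, nonnegative, compactly supported multiple of its surface measure. The $L^2$ Fourier restriction problem is to find all $p$ for which
\begin{equation}\label{eq:FR}
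\Big(\int|\widehat f|^2\dd\mu\Big)^{1/2}\le C\|f\|_{L^p(\R^3)},\qquad f\in\mathcal S(\R^3).
\end{equation}
For non-vanishing Gaussian curvature the answer goes back to P.A.~Tomas and E.M.~Stein \cite{To75} and A.~Greenleaf \cite{Grl81}. For degenerate surfaces the decay of $\widehat\mu$ no longer determines the range of $p$. Building on the work of A.N.~Varchenko \cite{Var76}, Ikromov and M\"uller expressed this range through Newton polyhedra. Their result is as follows; the terminology is recalled in Subsection \ref{ss:concepts}.

\begin{theorem}[\cite{IM11b,IM16}]\label{thm:IM}
Let $S$ be the graph of a smooth, linearly adapted function $\phi$ of finite type, and let $\mu$ be supported close to the origin. If $\phi$ is adapted, then \eqref{eq:FR} holds for $p'\ge2h(\phi)+2$. If $\phi$ is not adapted and satisfies Condition~(R), then \eqref{eq:FR} holds for $p'\ge 2h^{\res}(\phi)+2$.
\end{theorem}

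Condition (R) asks for a certain factorisation of $\phi$. Analytic functions satisfy it, but it can be destroyed by adding a flat function. M\"uller asked what happens for flat perturbations of $(x_2-x_1^m)^n$ in \cite[Section 6, Problem 8]{Problems}. Recently W.~Li, H.~Wang and H.~Wang \cite{LWW26} obtained the optimal range, without the endpoint, for flat perturbations of the functions $x_1^k a(x)(x_2-\psi(x_1))^n$ with $k<n$ and $a(0)\neq0$.

This article concerns the mixed norm version of \eqref{eq:FR},
\begin{equation}\label{eq:mixed}
\Big(\int|\widehat f(\xi,\phi(\xi))|^2\eta(\xi)\dd\xi\Big)^{1/2}\le C\|f\|_{L^{p_3}_{x_3}(L^{p_1}_{(x_1,x_2)})},\qquad f\in\mathcal S(\R^3),
\end{equation}
where $\eta\ge0$ is smooth and supported near $0$. Throughout we write
\[
r=p_1',\qquad q=p_3'.
\]
By duality, \eqref{eq:mixed} is the $L^q_tL^r_x$ Strichartz estimate for the equation $\partial_tu=i\phi(D)u$ in $\R^2$, with $L^2$ data of low frequency (cf.\ \cite{Str77,GV92,KT98}). Palle \cite{Pa21} showed that $(1/r,1/q)$ has to lie in a polygon $\PP$ determined by $\phi$. He proved the converse, up to one vertex where it may fail, when $\phi$ is adapted, and when $h_{\lin}(\phi)<2$ and $\phi$ satisfies a consequence of Condition (R). He expected the converse to hold in general. Mixed homogeneous surfaces were subsequently studied in \cite{Pa23}.

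We prove the converse for all smooth $\phi$ of finite type. We do so by finding the sharp decay of $e^{it\phi(D)}\eta(D)$ as an operator from $L^{r'}$ to $L^r$. This fixed time problem goes back to M.~Sugimoto's work on hyperbolic equations \cite{Sug98}. The critical exponent has been determined for classes of surfaces of height at most two in \cite{II23,AI24}.

Our method differs from that of \cite{IM16,Pa21}, and we do not use Theorem \ref{thm:IM}. The starting point is that every vertex of $\PP$ which causes difficulty has $r\ge6$, and $6$ is the critical exponent for plane curves. This allows us to reduce all cases to a single $L^{6/5}-L^6$ estimate near a curve, Proposition \ref{prop:key}. To prove it we decompose dyadically according to the distance from an auxiliary curve, and apply the decoupling theorem of J.~Bourgain and C.~Demeter \cite{BD15} at fixed time. Such a decomposition, combined with decoupling, also appears in \cite[Section 2]{LWW26}, where it loses the endpoint. Two further ingredients recover the endpoint. One is an off-diagonal decoupling inequality without $\eps$-loss. The other bounds an oscillatory multiplier by the area of the largest parallelogram on which its phase is essentially affine. The first adapts the $\eps$-removal arguments of \cite{Bou93,KV16} and the bilinear method of \cite{TVV98}. (For lossless decoupling on the diagonal, with exponents below $6$, see \cite{Du26}; we do not need that result.) The second borrows from \cite{LY21,Li22} the idea of decoupling the set where the Hessian determinant is small.

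The article is organised as follows. Subsections \ref{ss:concepts} and \ref{ss:main} contain the definitions and the main results. In Section \ref{s:nec} we recall the necessary conditions and compute the vertices of $\PP$. The two ingredients just mentioned are proved in Section \ref{s:aux}. Section \ref{s:adapted} treats the adapted case and the region away from the principal root jet. Proposition \ref{prop:key} is proved in Section \ref{s:key}, and in Section \ref{s:root} we apply it near the principal root jet and finish the proofs.

We use $\lesssim$, $\gtrsim$, $\sim$ and $\ll$ in the usual way, and constants may change from line to line. A family of smooth functions is called \emph{bounded} if each derivative is uniformly bounded on compact sets. For amplitudes we also require the supports to lie in a fixed compact set. Implicit constants may depend on these bounds.

\subsection{Fundamental concepts and basic assumptions}\label{ss:concepts}

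Let $\phi$ be smooth and real-valued near $0\in\R^2$, with $\phi(0)=0$ and $\nabla\phi(0)=0$. We assume that $\phi$ is of \emph{finite type}, meaning that its Taylor series at $0$ is not zero. The \emph{Newton polyhedron} $\NN(\phi)$ is the convex hull of the quadrants $\alpha+[0,\infty)^2$ with $\partial^\alpha\phi(0)\ne0$. Its boundary meets the bisectrix $t_1=t_2$ at a point $(d,d)$. The number $d=d(\phi)\ge1$ is the \emph{Newton distance}, and the smallest face containing $(d,d)$ is the \emph{principal face}. For a weight $\tilde\kappa\in[0,\infty)^2$ we write $L_{\tilde\kappa}$ for the line $\tilde\kappa_1t_1+\tilde\kappa_2t_2=1$.

The \emph{height} $h=h(\phi)$ and the \emph{linear height} $h_{\lin}(\phi)$ are the suprema of the Newton distance over all smooth, respectively linear, coordinate systems at $0$. We call $\phi$ \emph{adapted} if $d=h$, and \emph{linearly adapted} if $d=h_{\lin}(\phi)$. \emph{Varchenko's exponent} $\nu(\phi)$ equals $1$ if $h\ge2$ and the principal face is a vertex in some adapted coordinate system. Otherwise it equals $0$.

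The problem \eqref{eq:mixed} is invariant under linear changes of $\xi$ and under adding affine functions to $\phi$ (see \cite[Subsections 1.1 and 3.1]{Pa21}). So the normalisation above is harmless, and we always assume that $\phi$ is linearly adapted.

Suppose that $\phi$ is not adapted. We use the following facts from \cite{IM11a}, \cite[Sections 1 and 2.2]{IM11b} and \cite[Chapter 1]{IM16}. After possibly interchanging the coordinates, the principal face is a compact edge on a line $L_\kappa$, and $m=\kappa_2/\kappa_1\ge2$ is an integer. The part $\phi_\kappa$ of the Taylor series with exponents on $L_\kappa$ has a real root $\xi_2=b_1\xi_1^m$, $b_1\ne0$, of multiplicity $B_0>d$. There is a smooth function $\psi(\xi_1)=b_1\xi_1^m+O(\xi_1^{m+1})$, the \emph{principal root jet}, such that
\[
\phi^a(y)=\phi(y_1,y_2+\psi(y_1))
\]
is adapted. If $\nu(\phi)=1$, we follow the convention of \cite[Section 2.2]{IM11b} and choose $\psi$ so that $(h,h)$ is a vertex of $\NN(\phi^a)$. This may require one more step of Varchenko's algorithm, which does not affect $\NN(\phi^a)$ on or above the bisectrix.

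The line $L_\kappa$ supports $\NN(\phi^a)$, and the lowest point of contact is a vertex $(A_0,B_0)$ with
\begin{equation}\label{eq:A0B0}
A_0+mB_0=(m+1)d,\qquad A_0<d<B_0.
\end{equation}
Starting from this vertex and moving to the right, let $(A_l,B_l)$, $l=0,\dots,n$, be the vertices of $\NN(\phi^a)$ with $A_l\le B_l$. (This numbering differs from that in \cite{Pa21}.) They are integer points with $B_l\ge h>1$, so $B_l\ge2$. We put
\[
a_0=m,\qquad a_l=\frac{A_l-A_{l-1}}{B_{l-1}-B_l}\quad(1\le l\le n),
\]
so that $a_0<a_1<\dots<a_n$.

The \emph{augmented Newton polyhedron} $\NN^{\res}(\phi^a)$ is the convex hull of $\NN(\phi^a)$ and the ray $L_\kappa\cap\{t_2\ge B_0\}$. The \emph{restriction height} is defined by requiring that the line $t_2=t_1+m+1$ enters $\NN^{\res}(\phi^a)$ at $t_2=h^{\res}(\phi)+1$.

\subsection{The main results}\label{ss:main}

If $\phi$ is adapted, let $\PP$ be the set of all $(1/r,1/q)\in[0,1]^2$ with
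\begin{equation}\label{eq:principal}
\frac1{dr}+\frac1q\le\frac1{2d}.
\end{equation}
If $\phi$ is not adapted, let $\PP$ be the set of all $(1/r,1/q)\in[0,1]^2$ such that
\begin{equation}\label{eq:knapp}
\frac{(1+m)\tilde\kappa_1}{r}+\frac1q\le\frac{\tilde\kappa_1+\tilde\kappa_2}2
\quad\text{for every supporting line $L_{\tilde\kappa}$ of $\NN^{\res}(\phi^a)$.}
\end{equation}
The choice $\tilde\kappa=\kappa$ gives \eqref{eq:principal}.

\begin{theorem}\label{thm:main}
Let $\phi$ be any smooth, linearly adapted function of finite type. There is a neighbourhood $\Omega$ of $0$ with the following property. If $0\le\eta\in C_c^\infty(\Omega)$ and $\eta(0)\neq0$, then \eqref{eq:mixed} holds if and only if $(1/p_1',1/p_3')\in\PP$, with one exception: it fails at the point $(0,1/(2h))$ when $h=1$ or $\nu(\phi)=1$.
\end{theorem}

The negative statements and the adapted case are due to Palle. What is new is the sufficiency for non-adapted $\phi$ with $h_{\lin}(\phi)\ge2$, even for analytic $\phi$, and the absence of any factorisation hypothesis. Taking $p_1=p_3$ we obtain:

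\begin{corollary}\label{cor:R}
Theorem \ref{thm:IM} holds without Condition (R). In particular, if $m,k\geq2$ are integers and $\phi=(\xi_2-\xi_1^m)^k+R(\xi)$ with $R$ flat at $0$, then \eqref{eq:FR} holds for all $p'\ge\max\{2k,\,2+2mk/(m+1)\}$.
\end{corollary}

Theorem \ref{thm:main} will follow from a fixed time estimate.

\begin{theorem}\label{thm:decay}
Let $\phi$ be as in Theorem \ref{thm:main}. There is a neighbourhood $\Omega$ of $0$ such that for all $\eta\in C_c^\infty(\Omega)$ and all $(1/r,1/q)\in\PP$ with $r<\infty$,
\begin{equation}\label{eq:decay}
\|e^{it\phi(D)}\eta(D)g\|_{L^r(\R^2)}\le C(1+|t|)^{-2/q}\|g\|_{L^{r'}(\R^2)},\qquad t\in\R.
\end{equation}
If $\eta(0)\ne0$ and $2\le r<\infty$, then \eqref{eq:decay} holds for no other $q$.
\end{theorem}

For example, let $\phi=(\xi_2-\xi_1^2)^6+\xi_1^3(\xi_2-\xi_1^2)^5+R(\xi)$ with $R$ flat. Then $h_{\lin}(\phi)=4$ and $h=5$, and Lemma \ref{lem:vertices} below shows that $\PP$ has the vertices $(0,0)$, $(\frac12,0)$, $(\frac16,\frac1{12})$, $(\frac1{15},\frac1{10})$ and $(0,\frac1{10})$. Even for $R=0$, the third and fourth of these cannot be reached by interpolating Theorem \ref{thm:IM} with the estimates on the axes.

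\section{Necessary conditions}\label{s:nec}

We quote the negative results that we need.

\begin{proposition}[{\cite[Propositions 2.1 and 4.1]{Pa21}}]\label{prop:nec}
Let $\eta\geq0$ have sufficiently small support and let $\eta(0)\ne0$. If \eqref{eq:mixed} holds, then $(1/r,1/q)\in\PP$. If $h=1$ or $\nu(\phi)=1$, then \eqref{eq:mixed} fails for $(1/r,1/q)=(0,1/(2h))$.
\end{proposition}

The polygon $\PP$ is a projective image of a part of the augmented Newton polyhedron.

\begin{lemma}\label{lem:vertices}
Let $\phi$ be non-adapted. For $q<\infty$ and $1/r\geq0$, the point $(1/r,1/q)$ belongs to $\PP$ if and only if
\begin{equation}\label{eq:proj}
\Big(\frac q2-(m+1)\frac qr,\ \frac q2\Big)\in\NN^{\res}(\phi^a).
\end{equation}
Moreover, $\PP$ is the convex hull of $(0,0)$, $(1/2,0)$, $(0,1/(2h))$ and the points
\[
V_l=\Big(\frac{B_l-A_l}{2(m+1)B_l},\ \frac1{2B_l}\Big),\qquad l=0,\dots,n.
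\]
\end{lemma}

\begin{proof}
After multiplication by $q$, the inequality in \eqref{eq:knapp} says that the point in \eqref{eq:proj} lies on or above $L_{\tilde\kappa}$. This proves the first claim. Hence $\PP$ is the closure of the image of $\NN^{\res}(\phi^a)\cap\{t_1\le t_2\}$ under the projective map
\[
(t_1,t_2)\mapsto\Big(\frac{t_2-t_1}{2(m+1)t_2},\ \frac1{2t_2}\Big).
\]
That set has the vertices $(A_l,B_l)$ and $(h,h)$, and two unbounded edges with directions $(-m,1)$ and $(1,1)$. The corresponding points at infinity are mapped to $(1/2,0)$ and $(0,0)$.
\end{proof}

In particular $\PP$ is not affected by our convention on $\psi$. Since $m\ge2$, we have $r\ge6$ at each $V_l$.

\section{Auxiliary results}\label{s:aux}

\subsection{Multiplier norms and oscillatory integrals}

For a bounded, compactly supported function $M$ on $\R^2$ and $2\le r\le\infty$, let $\|M\|_{[r]}$ denote the norm of $M(D):L^{r'}(\R^2)\to L^r(\R^2)$. The following properties are standard.
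\begin{enumerate}[(M1),itemsep=1mm]
\item We have $\|M\|_{[2]}=\|M\|_\infty$, $\|M\|_{[\infty]}=\|\check M\|_\infty$ and $\|M\|_{[6]}\lesssim\|M\|_{3/2}$. The function $\log\|M\|_{[r]}$ is convex in $1/r$. If $\supp M$ has diameter $O(1)$, then $\|M\|_{[r]}\lesssim\|M\|_{[6]}$ for $r\ge6$.
\item If $\Aff$ is an invertible affine map with Jacobian $|\Aff|$, then $\|M\|_{[r]}=|\Aff|^{1-2/r}\|M\circ\Aff\|_{[r]}$. Multiplying $M$ by $e^{i\ell}$, with $\ell$ real and affine, does not change the norms.
\item We have $\|bM\|_{[r]}\lesssim\|M\|_{[r]}$ if $b$, after an affine change of variables, has bounded support and bounded $C^3$ norm. For $r<\infty$ the same holds if $b$ is the characteristic function of a convex polygon with a bounded number of sides.
\item If the $M_k$ are supported in the dyadic annuli of a family of anisotropic dilations and $r<\infty$, then $\|\sum_kM_k\|_{[r]}\lesssim\sup_k\|M_k\|_{[r]}$. This follows from the Littlewood--Paley and Minkowski inequalities, as $1<r'\le2\le r$.
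\end{enumerate}

We use stationary phase and van der Corput's lemma as in \cite[Chapter VIII]{Ste93}, and also the following estimate.

\begin{theorem}[{\cite[Theorem 1.1]{IM11b}}]\label{thm:IMdecay}
If $\eta$ is smooth and supported in a sufficiently small neighbourhood of $0$, then $\|e^{it\phi}\eta\|_{[\infty]}\lesssim(1+|t|)^{-1/h}(\log(2+|t|))^{\nu(\phi)}$.
\end{theorem}

\subsection{Decoupling without loss}\label{ss:dec}

In this subsection $\psi$ denotes any real function in $C^3(\R)$ with
\begin{equation}\label{eq:class}
C_0^{-1}\le|\psi''|\le C_0,\qquad|\psi'''|\le C_0,
\end{equation}
and constants depend on $\psi$ only through $C_0$. To an interval $I=[s,s+\ell]$ we attach an affine map and a cap,
\begin{equation}\label{eq:AI}
\Aff_I(z)=\big(s+\ell z_1,\ \psi(s)+\ell\psi'(s)z_1+\ell^2z_2\big),\qquad\theta_I=\Aff_I([-C_0,C_0]^2).
\end{equation}
Fix a real $\chi\in C_c^\infty(\R^2)$ equal to $1$ on $[-C_0,C_0]^2$, and put $P_I=(\chi\circ\Aff_I^{-1})(D)$. For a dyadic number $N\ge1$ let $\II_N$ be the set of dyadic intervals of length $1/N$ in $[0,1]$. For $g=(g_I)_{I\in\II_N}$ we write
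\[
\mathsf Sg=\sum_{I\in\II_N}P_Ig_I,\qquad\|g\|_{\ell^2L^p}=\Big(\sum_I\|g_I\|_p^2\Big)^{1/2}.
\]
The Bourgain--Demeter theorem \cite[Theorem 1.1 and Section 7]{BD15} gives
\begin{equation}\label{eq:BD}
\|\mathsf Sg\|_6\le C_\eps N^\eps\|g\|_{\ell^2L^6}\qquad\text{for every }\eps>0.
\end{equation}
By Bernstein's inequality this implies the next proposition with an extra factor $N^\eps$. For us it is essential that this factor can be removed.

\begin{proposition}\label{prop:dec}
For $2<p<6$ we have $\|\mathsf Sg\|_6\le C_pN^{1/2-3/p}\|g\|_{\ell^2L^p}$.
\end{proposition}

\begin{proof}
After an affine shear we may assume $\psi(0)=\psi'(0)=0$.

\medskip\noindent{\bf Step 1.} We show that
\begin{equation}\label{eq:super}
\|\mathsf Sg\|_{r}\le C_r\|g\|_{\ell^2L^6}\qquad\text{for }r>6.
\end{equation}
Let $\|g\|_{\ell^2L^6}=1$ and $u=\mathsf Sg$. Since $\|P_Ig_I\|_\infty\lesssim N^{-1/2}\|g_I\|_6$, we have $\|u\|_\infty+\|\nabla u\|_\infty\lesssim1$. It is therefore enough to prove, for each $0<\eps<1$ and all sufficiently small $\alpha>0$, that
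\begin{equation}\label{eq:level}
|\{|u|>2\alpha\}|\lesssim_\eps\alpha^{-6-5\eps}.
\end{equation}
If $N\le\alpha^{-36}$, this follows from \eqref{eq:BD}. Assume that $N>\alpha^{-36}$.

Let $X$ be the union of the dyadic squares of side $\sim c\alpha$ which meet $\{|u|>2\alpha\}$. For small $c$ we have $|u|>\alpha$ on $X$, so $|X|\lesssim N^{1/4}\alpha^{-6}$ by \eqref{eq:BD}. Tile the plane by dyadic squares $Q$ of side $N$. Each non-empty set $X\cap Q$ has measure $\gtrsim\alpha^2$. By pigeonholing we can select $J$ of these sets, all of measure comparable to one number $\beta$, whose union $Y$ satisfies
\begin{equation}\label{eq:pigeon}
|X|\lesssim|Y|\log(2+|X|/\alpha^2).
\end{equation}
Note that $|Y|\sim J\beta$ and $J\lesssim N^{1/4}\alpha^{-8}$. With $f=\one_Yu/|u|$ we have
\begin{equation}\label{eq:dual}
\alpha|Y|\le\langle u,f\rangle\le\Big(\sum_I\|P_If\|_{6/5}^2\Big)^{1/2}.
\end{equation}

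Put $L=\alpha^{-\eps}$. For $I=[s,s+1/N]$ consider the tube
\[
\mathbb T_I=\{x:\ |x_1+\psi'(s)x_2|\le LN,\ |x_2|\le LN^2\}.
\]
Outside $\mathbb T_I$ the kernel of $P_I$ has $L^{6/5}$ norm $O_\eps(\alpha^2N^{-1/2})$, by its rapid decay. Also $|Y+\mathbb T_I|\lesssim JL^2N^3$. Using H\"older's inequality on $Y+\mathbb T_I$ and Young's inequality on its complement, we get
\begin{equation}\label{eq:holder}
\|P_If\|_{6/5}\lesssim(JL^2N^3)^{1/3}\|P_If\|_2+\alpha^2N^{-1/2}|Y|.
\end{equation}

The symbols of the $P_I$ have bounded overlap and are supported in an $O(N^{-2})$ neighbourhood of the graph of $\psi$. Therefore
\[
\sum_I\|P_If\|_2^2\lesssim N^{-2}\sup_\sigma\int|\widehat f|^2\dd\sigma,
\]
where $\sigma$ runs over the vertical translates of a fixed smooth measure on the graph. These measures satisfy $|\check\sigma(x)|\lesssim|x|^{-1/2}$ and the Tomas--Stein $L^{6/5}-L^2$ estimate. Write $f=\sum_Qf\one_Q$ and expand the square. We use the Tomas--Stein estimate for equal or adjacent squares, and the decay of $\check\sigma$ for all other pairs. This gives
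\[
\int|\widehat f|^2\dd\sigma\lesssim J\beta^{5/3}+N^{-1/2}|Y|^2.
\]
Together with \eqref{eq:dual} and \eqref{eq:holder} we obtain
\[
\alpha|Y|\lesssim L^{2/3}|Y|^{5/6}+\big(L^{2/3}J^{1/3}N^{-1/4}+\alpha^2\big)|Y|.
\]
Here $L^{2/3}J^{1/3}N^{-1/4}\lesssim\alpha^{-10/3}N^{-1/6}\le\alpha^2$, so for small $\alpha$ the last term can be absorbed. Thus $|Y|\lesssim\alpha^{-6-4\eps}$, and \eqref{eq:pigeon} yields \eqref{eq:level}.

\medskip\noindent{\bf Step 2.} Let $\tau,\tau'\subset[0,1]$ be dyadic intervals of length $k/N$, and let $\mathsf S_\tau g=\sum_{I\subset\tau}P_Ig_I$. Let $k_0$ be a large dyadic constant. Suppose either that $k=k_0$, or that $k>k_0$ and $\tau,\tau'$ are at distance at least $k/N$. We claim that for some $r\in(4,6)$, depending only on $p$,
\begin{equation}\label{eq:bil}
\|\mathsf S_\tau g\cdot\mathsf S_{\tau'}g'\|_{r/2}\lesssim N^{6/r-6/p}\,k^{1-6/r}\,\|g\|_{\ell^2L^p}\|g'\|_{\ell^2L^p}.
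\end{equation}
For $k=k_0$ this is Bernstein's inequality, provided $r\geq p$. Let $k>k_0$.

Rescaling by $\Aff_\tau$ preserves \eqref{eq:class} and the form of the operators $P_I$. So \eqref{eq:super} gives $\|\mathsf S_\tau g\|_{r_1}\lesssim(k/N)^{1/2-3/r_1}\|g\|_{\ell^2L^6}$ for all $r_1>6$. By H\"older's inequality, \eqref{eq:bil} holds with $(p,r)$ replaced by $(6,r_1)$.

It also holds with $(p,r)$ replaced by $(2,4)$. Indeed, the two Fourier supports lie in $O(N^{-2})$ neighbourhoods of arcs whose slopes differ by $\gtrsim k/N$. Hence one of them meets any translate of the reflection of the other in a set of area $O(N^{-3}k^{-1})$, and it remains to apply the Plancherel and Cauchy--Schwarz inequalities.

Now write $1/p=(1-\vartheta)/6+\vartheta/2$. Bilinear complex interpolation gives \eqref{eq:bil} with $1/r=(1-\vartheta)/r_1+\vartheta/4$. If $r_1$ is close to $6$, then $\max\{4,p\}<r<6$.

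\medskip\noindent{\bf Step 3.} We may assume $N>2k_0$. For intervals of length $k/N$, write $\tau\sim\tau'$ if their parents are equal or adjacent and, in case $k>k_0$, $\tau$ and $\tau'$ themselves are neither equal nor adjacent. Then
\[
(\mathsf Sg)^2=\sum_{k_0\le k<N}\ \sum_{\tau\sim\tau'}\mathsf S_\tau g\cdot\mathsf S_{\tau'}g,
\]
with $k$ dyadic. For fixed $k$ the Fourier supports of the summands lie in vertical strips whose doubles have bounded overlap. By interpolation between $L^2$ and $L^\infty$, the $L^{r/2}$ norm of the inner sum is then bounded by the $\ell^b$ sum of the $L^{r/2}$ norms, where $1/b=1-2/r$.

Suppose that $\|g_I\|_p\le N^{3/p}$ for all $I$, and that at most $e$ of the $g_I$ are non-zero. Let $e_\tau\le\min\{k,e\}$ be the number of those with $I\subset\tau$. By \eqref{eq:bil},
\begin{align*}
N^{-6/r}\|\mathsf Sg\|_r^2&\lesssim\sum_kk^{1-6/r}\Big(\sum_\tau e_\tau^b\Big)^{1/b}
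\le\sum_kk^{1-6/r}e^{1-2/r}\min\{k,e\}^{2/r}\lesssim e^{2-6/r}.
\end{align*}
The last sum converges at both ends because $4<r<6$.

Now fix functions $g_I$ with $\|g_I\|_p=N^{3/p}$, and equip $\R^2$ with the measure $N^{-3}\dd x$. We have shown that the linear map $(c_I)\mapsto\sum_Ic_IP_Ig_I$ is of restricted type $(a,r)$, where $1/a=1-3/r$. By Bernstein's inequality it is also bounded from $\ell^1$ to $L^\infty$. The point $(1/2,1/6)$ lies strictly between $(1/a,1/r)$ and $(1,0)$. So the Marcinkiewicz theorem \cite[Chapter V, Theorem 3.15]{SW71} shows that the map is bounded from $\ell^2$ to $L^6$, uniformly in $N$ and the $g_I$. This is the assertion.
\end{proof}

If $M_I$ is supported in $\theta_I$, then $\sum_IM_I(D)=\mathsf S\circ\mathrm{diag}(M_I(D))\circ\mathsf S^*$. Hence
\begin{equation}\label{eq:SMS}
\Big\|\sum_{I\in\II_N}M_I\Big\|_{[6]}\le\|\mathsf S\|_{\ell^2L^p\to L^6}^2\,\max_I\|M_I\|_{[p]}.
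\end{equation}

\begin{corollary}\label{cor:caps}
Let $M_I$, $I\in\II_N$, be supported in $\theta_I$, with $|M_I|\lesssim1$ and $\|M_I\|_{[6]}\le\gamma N^{-2}$. Then $\|\sum_IM_I\|_{[6]}\lesssim_\vartheta\gamma^{1-\vartheta}N^{-2}$ for every $0<\vartheta<1$.
\end{corollary}

\begin{proof}
Let $1/p=(1-\vartheta)/6+\vartheta/2$. Then $\|M_I\|_{[p]}\lesssim(\gamma N^{-2})^{1-\vartheta}$ by (M1), while $\|\mathsf S\|^2\lesssim N^{1-6/p}=N^{-2\vartheta}$ by Proposition \ref{prop:dec}.
\end{proof}

\subsection{Multipliers and flat parallelograms}\label{ss:flat}

For a real polynomial $P$ and a parallelogram $Q$, let $\omega(P,Q)$ be the supremum of the areas of all parallelograms $R\subset Q$ on which $P$ differs from some affine function by at most $1$.

\begin{proposition}\label{prop:poly}
Let $0<\eps<2/3$. For all real polynomials $P$ of degree at most $j$ and all parallelograms $Q$,
\[
\|e^{iP}\one_Q\|_{[6]}\le C_{j,\eps}\,\omega(P,Q)^{2/3-\eps}|Q|^\eps.
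\]
\end{proposition}

We begin with a decomposition lemma.

\begin{lemma}\label{lem:cover}
Let $Q=[-1,1]^2$, let $\eps>0$, and let $W_0\neq0$ be a real polynomial vanishing on the lines $\xi_2=\pm1$. Then $Q$ is the non-overlapping union of a finite family $\mathcal R$ of parallelograms and a finite union $G$ of closed convex polygons, such that $W_0$ has no zero in $G$ and, for all bounded $M$,
\[
\|M\one_{Q\setminus G}\|_{[6]}\le\tfrac12\max_{R\in\mathcal R}|R|^{-\eps}\|M\one_R\|_{[6]}.
\]
\end{lemma}

\begin{proof}
There is a finite set $E\subset[-1,1]$, containing $\pm1$, with the following property. Over each component of $[-1,1]\setminus E$, the zero set of $W_0$ in $Q$ is a finite union of disjoint graphs of analytic functions, each of which is affine or has nowhere vanishing second derivative. The top and bottom sides of $Q$ are among these graphs.

First we put into $\mathcal R$ vertical strips of $Q$ around the points of $E$, so thin that $\sum|R|^\eps\le1/6$. What remains of the zero set is a finite union of disjoint compact arcs. We cover the straight arcs by parallelograms with vertical sides, again so thin that $\sum|R|^\eps\le1/6$.

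After an affine change of variables, a curved arc is the graph over $[0,1]$ of a function satisfying \eqref{eq:class}. We cover it by the parallelograms $\Aff_I([0,1]\times[-C_0,C_0])$, $I\in\II_N$, which have area $\sim N^{-3}$. By \eqref{eq:BD} and \eqref{eq:SMS}, their union contributes at most
\[
CN^{\eps}N^{-3\eps}\max_R|R|^{-\eps}\|M\one_R\|_{[6]},
\]
where $C$ does not depend on $N$. For large $N$ the factors $CN^{-2\eps}$ of all curved arcs add up to at most $1/6$.

If the strips are fixed first and the other parallelograms are thin enough, then all of them lie in $Q$ and do not overlap. Their union is a neighbourhood of the zero set in $Q$. Let $G$ be the closure of the rest of $Q$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:poly}]
Fix $V\ge1$. Let $K$ be the supremum of $\|e^{iP}\one_Q\|_{[6]}/(\omega^{2/3-\eps}|Q|^\eps)$ over all triples $(P,Q,\omega)$ with $\deg P\le j$, $\omega(P,Q)\le\omega$ and $|Q|\le V\omega$. By (M1), $K$ is finite. It suffices to prove $K\le C_{j,\eps}+K/2$.

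Take such a triple. By (M2) we may assume $Q=[-1,1]^2$, and that $P$ has no affine part. Let $\Lambda=\sup_Q|D^2P|$, where $|D^2P|$ is the Hilbert--Schmidt norm. If $\Lambda\le1$, then $\omega\gtrsim1$ and there is nothing to prove. Otherwise put
\[
F=P/\Lambda,\qquad H=\det D^2F,\qquad\lambda=\sup_Q|H|\lesssim1,\qquad W=(1-\xi_2^2)\,|D^2F|^2\,H/\lambda,
\]
where $H/\lambda$ is read as $1$ if $\lambda=0$.

All polynomials $W$ arising in this way lie in a compact set of non-zero polynomials of bounded degree which vanish for $\xi_2=\pm1$. The set $G$ which Lemma \ref{lem:cover} gives for $W_0$ also works for every $W$ near $W_0$. By compactness, we can therefore choose $G$ and $\mathcal R$ from a finite list, depending only on $j$ and $\eps$, in such a way that $|W|\gtrsim1$ on $G$. Consequently
\begin{equation}\label{eq:good}
|D^2F|\gtrsim1\quad\text{and}\quad|H|\gtrsim\lambda\qquad\text{on a neighbourhood of $G$ of fixed size.}
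\end{equation}
For $R\in\mathcal R$ the triple $(P,R,\omega)$ is again admissible. So
\[
\|e^{iP}\one_{Q\setminus G}\|_{[6]}\le\tfrac12K\omega^{2/3-\eps}.
\]
Since $\omega(P,Q)\le\min\{\omega,|Q|\}$, it remains to show that $\|e^{iP}\one_G\|_{[6]}\lesssim\omega(P,Q)^{2/3}$. By (M1) and (M3), this follows from the two inequalities
\begin{equation}\label{eq:two}
\|e^{iP}\chi\|_{[\infty]}\lesssim\Lambda^{-1/2}(1+\Lambda\lambda)^{-1/2}\lesssim\omega(P,Q),
\end{equation}
for smooth bump functions $\chi$ supported in sufficiently small discs centred in $G$.

Near any point where $|D^2F|\gtrsim1$ we may rotate the coordinates so that $|\partial_2^2F|\gtrsim1$. Let $\xi_2=g(\xi_1,\sigma)$ be the local solution of $\partial_2F=\sigma$, and set $F^*(\xi_1,\sigma)=F(\xi_1,g)-\sigma g$. Then
\begin{equation}\label{eq:legendre}
\partial_1^2F^*=(H/\partial_2^2F)(\xi_1,g),\qquad\partial_\sigma F^*=-g.
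\end{equation}

For the first inequality in \eqref{eq:two}, consider $\int e^{i\Lambda(F(\xi)-\sigma'\xi_1-\sigma\xi_2)}\chi(\xi)\dd\xi$. If $\partial_2F-\sigma$ is not small on $\supp\chi$, integration by parts gives $O(\Lambda^{-1})$. Otherwise stationary phase in $\xi_2$ gives
\[
\Lambda^{-1/2}\int e^{i\Lambda(F^*(\xi_1,\sigma)-\sigma'\xi_1)}\tilde\chi(\xi_1,\sigma)\dd\xi_1+O(\Lambda^{-3/2}),
\]
with $\tilde\chi$ in a bounded family. By \eqref{eq:good} and \eqref{eq:legendre} we have $|\partial_1^2F^*|\gtrsim\lambda$, and van der Corput's lemma applies.

For the second inequality, choose $\xi^0\in\frac12Q$ with $|D^2F(\xi^0)|\gtrsim1$. Rotate as above and fix $\sigma=\partial_2F(\xi^0)$. As $H$ is a polynomial of bounded degree, $H$ and $\nabla H$ are $O(\lambda)$. So \eqref{eq:legendre} shows that $\partial_1^2F^*$ and $\partial_1^2g$ are both $O(\lambda)$. Let $\ell$ be the tangent line to $g(\cdot,\sigma)$ at $\xi_1^0$, and consider the parallelogram
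\[
|\xi_1-\xi_1^0|\le c(1+\Lambda\lambda)^{-1/2},\qquad|\xi_2-\ell(\xi_1)|\le c\Lambda^{-1/2}.
\]
On it we have $|\xi_2-g|\lesssim c\Lambda^{-1/2}$, and $F^*$ is within $O(c^2/\Lambda)$ of an affine function. Since
\[
F(\xi)=\sigma\xi_2+F^*(\xi_1,\sigma)+O(|\xi_2-g|^2),
\]
the polynomial $P=\Lambda F$ is within $O(c^2)$ of an affine function there. Taking $c$ small proves \eqref{eq:two}.
\end{proof}

We now pass to smooth phases. For $v\in\R^2$ write $\partial_v=v\cdot\nabla$. We call a pair of vectors $(v,w)$ \emph{$(T,j)$-flat} for $F$ at $z$ if
\[
|\partial_v^{i_1}\partial_w^{i_2}F(z)|\le T^{-1}\qquad\text{for }2\le i_1+i_2\le j.
\]

\begin{corollary}\label{cor:smooth}
Let $F=P+R$, where $P$ is a real polynomial of degree at most $j$ and $R$ is real-valued. Let $R$ and the amplitude $a$ range over bounded families, and let $T\ge1$ and $\beta>0$. Suppose that $|\det(v,w)|\lesssim T^{-\beta}$ whenever $(v,w)$ is $(T,j)$-flat for $F$ at a point within a fixed distance of $\supp a$. Then
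\[
\|e^{iTF}a\|_{[6]}\lesssim_\eps T^{-2\beta/3+\eps}\qquad\text{for every }\eps>0,
\]
with a constant independent of the coefficients of $P$.
\end{corollary}

\begin{proof}
We may assume that $T$ is large. Cover $\supp a$ by $O(T^{2\eps})$ non-overlapping squares $Q$ of side $T^{-\eps}$, each of which meets it. Let $R_Q$ be the Taylor polynomial of $R$ at the centre of $Q$. We take its degree, depending on $j$ and $\eps$, so large that $T(R-R_Q)$ is bounded in $C^{j+3}(2Q)$. With $P_Q=T(P+R_Q)$, (M3) gives $\|e^{iTF}a\one_Q\|_{[6]}\lesssim\|e^{iP_Q}\one_Q\|_{[6]}$.

Suppose that $P_Q$ is within $1$ of an affine function on $z+[-1,1]v+[-1,1]w\subset Q$. All norms on a space of polynomials of bounded degree are equivalent, so $|\partial_v^{i_1}\partial_w^{i_2}P_Q(z)|\lesssim1$ for $i_1+i_2\ge2$. Since $|v|,|w|\le1$, it follows that $(cv,cw)$ is $(T,j)$-flat for $F$ at $z$, for a constant $c>0$. Hence $\omega(P_Q,Q)\lesssim T^{-\beta}$. Apply Proposition \ref{prop:poly}, sum over $Q$, and rename $\eps$.
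\end{proof}

\section{The adapted case and the region away from the principal root jet}\label{s:adapted}

In proving \eqref{eq:decay} we may assume $t\ge1$. By (M3), it suffices to treat one cutoff $\eta$ which equals $1$ near $0$. This section contains no new ideas; it follows \cite{IM11b}, \cite[Chapter 3]{IM16} and \cite[Section 4]{Pa21}.

\subsection{The adapted case}

Here \eqref{eq:decay} amounts to $\|e^{it\phi}\eta\|_{[r]}\lesssim t^{-(1-2/r)/h}$ for $2\le r<\infty$. If $\nu(\phi)=0$, this follows from Theorem \ref{thm:IMdecay} and (M1).

Let $\nu(\phi)=1$. By \cite[Section 2.1]{IM11b} there is a weight $\kappa$ with $\kappa_1,\kappa_2>0$ and $\kappa_1+\kappa_2=1/h$ such that the pieces $M_k$ of $e^{it\phi}\eta$ on the annuli $|\xi_1|^{1/\kappa_1}+|\xi_2|^{1/\kappa_2}\sim2^{-k}$ satisfy
\[
\|M_k\|_{[\infty]}\lesssim2^{-k/h}(1+2^{-k}t)^{-1/h}\le t^{-1/h}.
\]
We apply (M1) to each piece and then sum by (M4).

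\subsection{Reduction to the principal root jet}

From now on $\phi$ is non-adapted. Choose $\chi\in C_c^\infty(\R^2\setminus\{0\})$ with $\sum_s\chi(\xi_1/s,\xi_2/s^m)=1$ for $\xi\ne0$, where $s$ runs over the powers of $2$. Let $\chi_0\in C_c^\infty([-2,2])$ equal $1$ on $[-1,1]$. For a small $\delta_1>0$, to be fixed in Section \ref{s:root}, put
\[
M_s=e^{it\phi(\xi)}\chi\Big(\frac{\xi_1}s,\frac{\xi_2}{s^m}\Big),\qquad
M_s^{\rm near}=M_s\,\chi_0\Big(\frac{\xi_2-\psi(\xi_1)}{\delta_1s^m}\Big),\qquad
M_s^{\rm far}=M_s-M_s^{\rm near}.
\]
We take $\eta$ so that $e^{it\phi}\eta=\sum_{s\le s_0}M_s$, with $s_0$ small in terms of $\delta_1$.

\begin{lemma}\label{lem:far}
For every $\delta_1>0$ there is $s_0>0$ such that $\|M_s^{\rm far}\|_{[r]}\lesssim t^{-2/q}$ for all $s\le s_0$, $t\geq1$ and $(1/r,1/q)\in\PP$.
\end{lemma}

\begin{proof}
By \eqref{eq:principal} and (M1) it is enough to show $\|M_s^{\rm far}\|_{[\infty]}\lesssim t^{-1/d}$. As $s\to0$, the functions $s^{-(m+1)d}\phi(s\xi_1,s^m\xi_2)$ converge in $C^\infty$ to $\phi_\kappa$. By (M2) and compactness, it therefore suffices to prove the following. If $v$ is a point off the curve $\xi_2=b_1\xi_1^m$, then $\|e^{iTF}a\|_{[\infty]}\lesssim T^{-1/d}$ for amplitudes $a$ supported near $v$, uniformly for $F$ close to $\phi_\kappa$.

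We can write
\[
\phi_\kappa=c\,\xi_1^\alpha(\xi_2-b_1\xi_1^m)^{B_0}\prod_{i=1}^k(\xi_2-c_i\xi_1^m),\qquad\alpha+mk=A_0<d,
\]
with complex numbers $c_i\ne b_1$.

Let $d\ge2$. If $D^2\phi_\kappa(v)=0$, then Euler's identity gives first $\nabla\phi_\kappa(v)=0$ and then $\phi_\kappa(v)=0$. The order of this zero is at most $\max\{\alpha,k\}<d$. So in every case some directional derivative of order between $2$ and $d$ is non-zero at $v$, and van der Corput's lemma gives the claim.

Let $d<2$. Then \eqref{eq:A0B0} forces $\phi_\kappa=c\,\xi_1^\alpha(\xi_2-b_1\xi_1^m)^2$ with $\alpha\in\{0,1\}$. If $\alpha=1$ and $v_1=0$, the Hessian at $v$ is non-degenerate and we get the decay $T^{-1}$. Otherwise $\partial_2\phi_\kappa(v)$ and $\partial_2^2\phi_\kappa(v)$ are non-zero, and we apply stationary phase in $\xi_2$. The critical value of $\phi_\kappa-\sigma\xi_2$ is
\[
-\sigma b_1\xi_1^m-\frac{\sigma^2}{4c\,\xi_1^\alpha},
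\]
and only $\sigma$ close to $\partial_2\phi_\kappa(v)\neq0$ matter. The $\xi_1$-derivative of order $m+\alpha$ of this function does not vanish. So van der Corput's lemma gives the total decay exponent $\frac12+\frac1{m+\alpha}\ge\frac{m+1}{2m+\alpha}=\frac1d$. All these arguments are stable under small perturbations of the phase.
\end{proof}

\section{Uniform estimates near a curve}\label{s:key}

The following proposition is the core of the article. It makes no assumption on the zeros of $\Phi$ or on how $\Phi$ depends on $y_1$. This is why Condition (R) is not needed.

\begin{proposition}\label{prop:key}
Let $B\ge2$ be an integer. Let the real functions $\psi(y_1)$ and $\Phi(y_1,y_2)$ and the amplitude $a(y_1,y_2)$ range over bounded families, and assume that
\begin{equation}\label{eq:hyp}
|\psi''(y_1)|\gtrsim1\quad\text{and}\quad\sum_{j=2}^B|\partial_2^j\Phi(y)|\gtrsim1\qquad\text{for }y\in\supp a.
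\end{equation}
Then there is $\delta_0>0$, depending only on these bounds, such that for $0<\delta\le\delta_0$ and $T\ge0$ the multiplier
\[
M(\xi)=\big(ae^{iT\Phi}\big)\Big(\xi_1,\frac{\xi_2-\psi(\xi_1)}\delta\Big)
\]
satisfies $\|M\|_{[r]}\lesssim\delta(1+T)^{-1/B}$ for $6\le r\le\infty$.
\end{proposition}

\subsection{First reductions}

By (M1) we may take $r=6$. We may also assume $T\ge1$, since otherwise the factor $e^{i(T-1)\Phi}$ can be absorbed into $a$. We apply a partition of unity and lower $B$ if necessary, which only strengthens the claim. Then $a$ is supported in a disc of small radius $c$, and $|\psi''|\gtrsim1$ and $|\partial_2^B\Phi|\gtrsim1$ on a concentric disc of fixed radius much larger than $c$. Put
\[
\varphi(\xi)=\Phi\Big(\xi_1,\frac{\xi_2-\psi(\xi_1)}\delta\Big),\qquad
\Theta=\begin{cases}\partial_2^{B-1}\Phi,&B\ge3,\\[1mm]
\partial_2\Phi-\delta\,\dfrac{\det D^2\Phi}{\psi''\,\partial_2^2\Phi},&B=2.\end{cases}
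\]
Throughout this section the points $\xi$ and $y$ are related by $\xi=(y_1,\psi(y_1)+\delta y_2)$. A direct calculation gives
\[
\delta^{B-1}\partial_2^{B-1}\varphi=\Theta\quad(B\ge3),\qquad\delta^3\det D^2\varphi=-\psi''\,\partial_2^2\Phi\cdot\Theta\quad(B=2).
\]

For small $\delta$ we have $|\partial_2\Theta|\gtrsim1$ on the larger disc. It follows that there is a function $\gamma$, belonging to a bounded family, such that $|\Theta(y)|\gtrsim|y_2-\gamma(y_1)|$ on the disc of radius $2c$. Indeed, if $|\Theta|\ge c$ there, we take $\gamma=0$. Otherwise the implicit function theorem describes the zero set of $\Theta$ as the graph of such a function.

We now replace $\psi$ by $\psi+\delta\gamma$, and $\Phi(y)$ and $a(y)$ by $\Phi(y_1,y_2+\gamma(y_1))$ and $a(y_1,y_2+\gamma(y_1))$. This changes neither $M$ nor $\varphi$, and for small $\delta$ it preserves the hypotheses. Thus, for $y$ in a neighbourhood $U$ of $\supp a$ of fixed size, we have $|\psi''|\sim|\partial_2^B\Phi|\sim1$ and
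\begin{equation}\label{eq:lower}
\delta^{B-1}|\partial_2^{B-1}\varphi(\xi)|\gtrsim|y_2|\quad(B\ge3),\qquad
\delta^3|\det D^2\varphi(\xi)|\gtrsim|y_2|\quad(B=2).
\end{equation}
After translating in $y_1$ and modifying $\psi$ away from $U$, we may assume that $y_1\in[1/4,3/4]$ on $\supp a$ and that $\psi$ satisfies \eqref{eq:class}.

For $s\in[0,1]$ let $F^s=\varphi\circ\Aff_{[s,s+\sqrt\delta]}$, with the notation \eqref{eq:AI}. Explicitly,
\begin{equation}\label{eq:Fs}
F^s(z)=\Phi\Big(s+\sqrt\delta z_1,\ z_2-\frac{\psi(s+\sqrt\delta z_1)-\psi(s)-\sqrt\delta\psi'(s)z_1}{\delta}\Big).
\end{equation}
These functions form a bounded family, and in every $C^k$ norm on compact sets
\begin{equation}\label{eq:model}
F^s(z)=f(z_2-bz_1^2)+O(\sqrt\delta),\qquad\text{where }f=\Phi(s,\cdot),\quad b=\psi''(s)/2.
\end{equation}

\subsection{The size of flat pairs}

Away from the curve $y_2=0$, flat pairs span a smaller area than the critical value $\delta^{3/2}T^{-3/(2B)}$.

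\begin{lemma}\label{lem:flat}
Let $y\in U$ and $|y_2|\sim\varrho$, where $T^{-1/B}\le\varrho\lesssim1$. If $\delta$ is small enough and $(v,w)$ is $(T,2B)$-flat for $\varphi$ at $\xi$, then
\[
|\det(v,w)|\lesssim\delta^{3/2}\,T^{-3/(2B)}\,(T\varrho^B)^{-1/B^2}.
\]
\end{lemma}

\begin{proof}
We pass to $F=F^{y_1}$ and the point $z=(0,y_2)$. The change of variables has Jacobian $\delta^{3/2}$. So for a pair $(v,w)$ which is flat for $F$ at $z$, we must prove the estimate without the factor $\delta^{3/2}$. All derivatives of $F$ below are taken at $z$.

If $B=2$, then $|\det D^2F|\gtrsim\varrho$ by \eqref{eq:lower}, and
\[
\det(v,w)^2\,|\det D^2F|=|\partial_v^2F\,\partial_w^2F-(\partial_v\partial_wF)^2|\le2T^{-2}.
\]
Hence $|\det(v,w)|\lesssim T^{-1}\varrho^{-1/2}=T^{-3/4}(T\varrho^2)^{-1/4}$, as required.

Let $B\ge3$, and assume $\det(v,w)\ne0$. Replacing $(v,w)$ by $(v\cos\alpha+w\sin\alpha,\,-v\sin\alpha+w\cos\alpha)$ preserves the determinant, and preserves flatness up to a constant. We may thus prescribe the direction of one of the two vectors. Let $f$ and $b$ be as in \eqref{eq:model}, and let $c_1>0$ be a small constant.

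\medskip\noindent{\bf Case 1. $|f'(y_2)|\le c_1$.} We claim that if $c_1$ and $\delta$ are small, then
\begin{equation}\label{eq:lines}
\sum_{k=2}^{2B}|\partial_e^kF|\gtrsim1\qquad\text{for all unit vectors }e.
\end{equation}
The $2B$-jet of $f$ at $y_2$, the number $b$ and the vector $e$ range over a compact set on which $f^{(B)}(y_2)\neq0$ and $b\neq0$. So by \eqref{eq:model} it suffices to show that the sum is non-zero when $F=f(z_2-bz_1^2)$ and $f'(y_2)=0$. In that case $f-f(y_2)$ vanishes at $y_2$ to some exact order $k$ with $2\le k\le B$. The function
\[
u\mapsto f(y_2+ue_2-bu^2e_1^2)-f(y_2)
\]
then vanishes at $0$ to exact order $k$ if $e_2\ne0$, and to exact order $2k$ if $e_2=0$. This proves \eqref{eq:lines}.

Take $w$ vertical. By \eqref{eq:lines} we have $|v|\lesssim T^{-1/(2B)}$. By \eqref{eq:lower}, and since $B-1\ge2$, we have $\varrho|w|^{B-1}\lesssim T^{-1}$. Therefore
\[
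|\det(v,w)|\lesssim T^{-1/(2B)}(T\varrho)^{-1/(B-1)}=T^{-3/(2B)}(T\varrho^B)^{-1/(B(B-1))},
\]
which is sufficient.

\medskip\noindent{\bf Case 2. $|f'(y_2)|>c_1$.} By \eqref{eq:model} we have $|\partial_1^2F|\gtrsim1$ and $\partial_1\partial_2F=O(\sqrt\delta)$. Take $v$ horizontal, so that $|v|\lesssim T^{-1/2}$. Let $c_2>0$ be a small constant. If $|w_1|\le c_2|w|$, then $|\partial_w^BF|\gtrsim|w|^B$, and so $|w|\lesssim T^{-1/B}$. If $|w_1|>c_2|w|$ and $\delta$ is small, then $|\partial_v\partial_wF|\gtrsim|v||w|$, and so $|v||w|\lesssim T^{-1}$. In both cases
\[
|\det(v,w)|\lesssim T^{-1/2-1/B}=T^{-3/(2B)}T^{-(B-1)/(2B)}.
\]
This is sufficient, because $T\gtrsim T\varrho^B\geq1$ and $(B-1)/(2B)\ge1/B^2$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:key}}

Let $\varrho$ run over the numbers $N^{-2}/\delta$ with $N$ dyadic, and let $\varrho_0$ be the least of them which is at least $T^{-1/B}$. By a smooth dyadic partition of unity in $y_2$ we write
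\[
M=\sum_{\varrho_0\le\varrho\lesssim1}M_\varrho,
\]
where $|y_2|\lesssim\varrho_0$ on the support of $M_{\varrho_0}$, and $|y_2|\sim\varrho$ on the support of $M_\varrho$ for $\varrho>\varrho_0$.

Fix $\varrho$ and let $N=(\delta\varrho)^{-1/2}$, which is large. Then $M_\varrho$ is supported in an $O(N^{-2})$ neighbourhood of the graph of $\psi$. A smooth partition of unity in $\xi_1$ at scale $1/N$ gives $M_\varrho=\sum_{I\in\II_N}M_{\varrho,I}$. If $C_0$ is large enough, $M_{\varrho,I}$ is supported in $\theta_I$.

For $\varrho=\varrho_0$ we use only the trivial bound $\|M_{\varrho,I}\|_{[6]}\lesssim|\theta_I|^{2/3}\sim N^{-2}$. Corollary \ref{cor:caps} then gives
\[
\|M_{\varrho_0}\|_{[6]}\lesssim\delta\varrho_0\sim\delta T^{-1/B}.
\]

Let $\varrho>\varrho_0$, and put $\lambda=T\varrho^B\ge1$. For $I=[s,s+1/N]$ we have
\[
M_{\varrho,I}\circ\Aff_I=e^{i\lambda F_I}a_I,\qquad F_I(z)=\varrho^{-B}F^s(\sqrt\varrho\,z_1,\varrho z_2),
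\]
where the amplitudes $a_I$ form a bounded family. Expand $F^s$ at $0$ to order $2B-1$. The remainder vanishes to order $2B$, so its contribution to $F_I$ lies in a bounded family. Thus $F_I$ has the form required in Corollary \ref{cor:smooth}, with $j=2B$. Its polynomial part may have large coefficients, but this does not matter there.

Points within a small fixed distance of $\supp a_I$ correspond to points $y\in U$ with $|y_2|\sim\varrho$. A pair is $(\lambda,2B)$-flat for $F_I$ exactly when its image under the linear part of $\Aff_I$ is $(T,2B)$-flat for $\varphi$. Since $|\Aff_I|=(\delta\varrho)^{3/2}$, Lemma \ref{lem:flat} shows that such pairs satisfy
\[
|\det(v,w)|\lesssim\lambda^{-3/(2B)-1/B^2}.
\]
By Corollary \ref{cor:smooth} and (M2),
\[
\|M_{\varrho,I}\|_{[6]}\lesssim_\eps N^{-2}\lambda^{-1/B-2/(3B^2)+\eps}.
\]
We apply Corollary \ref{cor:caps}, with $\eps$ and $\vartheta$ small in terms of $B$, and find
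\[
\|M_\varrho\|_{[6]}\lesssim\delta\varrho\,\lambda^{-1/B-1/(2B^2)}=\delta\,T^{-1/B}\,(T\varrho^B)^{-1/(2B^2)}.
\]
Summing over $\varrho\geq T^{-1/B}$ gives $O(\delta T^{-1/B})$. This proves Proposition \ref{prop:key}. \qed

\section{The region near the principal root jet}\label{s:root}

\subsection{Estimates at the vertices}

We return to the notation of Section \ref{s:adapted}.

\begin{proposition}\label{prop:near}
There are $\delta_1,s_0>0$ such that $\|M_s^{\rm near}\|_{[r]}\lesssim t^{-2/q}$ for all $s\le s_0$ and $t\geq1$, whenever $(1/r,1/q)$ is one of the points $V_0,\dots,V_n$.
\end{proposition}

\begin{proof}
Fix $l$ and write $(A,B)=(A_l,B_l)$. At $V_l$ we have
\begin{equation}\label{eq:exps}
\frac2q=\frac1B,\qquad(m+1)\Big(1-\frac2r\Big)=m+\frac AB,\qquad r\ge6.
\end{equation}
We shall see that any sufficiently small $\delta_1$ works, provided that $s_0$ is small in terms of $\delta_1$.

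\medskip\noindent{\bf Step 1. Decomposition.} Let $\varrho$ run over the numbers $2^{-k}\delta_1s^m$, $k\ge0$, down to a smallest value $\varrho_0$. We take $\varrho_0=\delta_1s^m$ if $l=0$, and $\varrho_0\sim s^{a_l}$ if $l\ge1$. Write $M_s^{\rm near}=\sum_\varrho M_{s,\varrho}$, where $|\xi_2-\psi(\xi_1)|$ is $\lesssim\varrho_0$ on the piece with $\varrho=\varrho_0$, and is $\sim\varrho$ on the others. Put
\[
\Delta=\max_{0\le k\le l}s^{A_k}\varrho^{B_k},\qquad\Phi(y)=\Delta^{-1}\phi^a(sy_1,\varrho y_2),\qquad\psi_s(y_1)=s^{-m}\psi(sy_1),\qquad\delta=\frac\varrho{s^m}\le\delta_1.
\]
Then
\[
M_{s,\varrho}(s\xi_1,s^m\xi_2)=\big(ae^{it\Delta\Phi}\big)\Big(\xi_1,\frac{\xi_2-\psi_s(\xi_1)}\delta\Big),
\]
where $a$ belongs to a bounded family which does not depend on $\delta_1$. On $\supp a$ we have $|y_1|\sim1$, and also $|y_2|\sim1$ unless $\varrho=\varrho_0$. Since $\psi_s\to b_1y_1^m$ as $s\to0$, we have $|\psi_s''|\sim1$ there.

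\medskip\noindent{\bf Step 2. The rescaled phase.} Let $\Gamma$ be the part of the boundary of $\NN(\phi^a)$ from $(A_0,B_0)$ to $(A,B)$. If $c_{ij}$ are the Taylor coefficients of $\phi^a$, then those of $\Phi$ are $c_{ij}s^i\varrho^j/\Delta$. Let $\Phi_0$ be the sum of the terms with $(i,j)\in\Gamma$. By convexity its coefficients are bounded, and by the definition of $\Delta$ one of them has size $\sim1$. If $\varrho=\varrho_0$, then $\Delta\sim s^A\varrho^B$, so the coefficient of $y_1^Ay_2^B$ has size $\sim1$.

The terms with $(i,j)\in\NN(\phi^a)\setminus\Gamma$ are small, for the following reasons.
\begin{itemize}[itemsep=0mm]
\item If $j>B_0$, then $i+mj\ge A_0+mB_0$ gives $s^i\varrho^j/\Delta\le\delta^{j-B_0}\le\delta_1$.
\item If $B\le j\le B_0$, then $(i,j)$ lies strictly to the right of a point of $\Gamma$. So $s^i\varrho^j/\Delta$ is at most a positive power of $s$.
\item If $j<B$, then $i+a_lj>A+a_lB$. As $\varrho\gtrsim\delta_1s^{a_l}$, the quotient $s^i\varrho^j/(s^A\varrho^B)$ is at most $C\delta_1^{-B}$ times a positive power of $s$.
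\end{itemize}
Finally, $\Delta$ is bounded below by a fixed power of $s$ when $s\le\delta_1$, so Taylor remainders of high order are negligible. This takes care of any flat part of $\phi^a$. Hence, with $s_0$ small in terms of $\delta_1$, the functions $\Phi$ form a bounded family independent of $\delta_1$, and $\Phi-\Phi_0\to0$ in $C^\infty$ as $\delta_1\to0$.

\medskip\noindent{\bf Step 3. Verification of \eqref{eq:hyp}.} By compactness it suffices to prove the following for every non-zero polynomial $\Phi_0$ with exponents in $\Gamma$. If $y_1\ne0$, and if either $y_2\ne0$ or the monomial $y_1^Ay_2^B$ occurs in $\Phi_0$, then $\partial_2^j\Phi_0(y)\ne0$ for some $j$ with $2\le j\le B$.

If $l=0$ or $y_2=0$, we can take $j=B$. Let $l\ge1$ and $y_2\ne0$. Since $a_k>m\ge2$ for $k\geq1$, and since $A\le B$, we have
\[
2\le2(B_0-B)<A-A_0\le B.
\]
Thus $B\ge3$ and $B_0-B\le(B-1)/2\le B-2$. For fixed $y_1\ne0$, the function $\partial_2^2\Phi_0$ equals $y_2^{B-2}$ times a non-zero polynomial in $y_2$ of degree at most $B_0-B$. Its non-zero roots therefore have multiplicity at most $B-2$, which proves the claim.

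\medskip\noindent{\bf Step 4. Summation.} For small $\delta_1$ the hypotheses of Proposition \ref{prop:key} now hold with bounds independent of $\delta_1$. So we may also arrange $\delta_1\le\delta_0$. By that proposition, (M2) and \eqref{eq:exps},
\[
\|M_{s,\varrho}\|_{[r]}\lesssim s^{m+A/B}\,\frac\varrho{s^m}\,(t\Delta)^{-1/B}=t^{-1/B}\Big(\frac{s^A\varrho^B}\Delta\Big)^{1/B}.
\]
If $l=0$, there is only one piece, and $\Delta=s^A\varrho^B$. If $l\ge1$, then
\[
\Delta\ge s^{A_{l-1}}\varrho^{B_{l-1}}=s^A\varrho^B(\varrho/s^{a_l})^{B_{l-1}-B},
\]
so the sum over $\varrho\gtrsim s^{a_l}$ is a geometric series of size $O(t^{-1/B})$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of \eqref{eq:decay}]
The adapted case was done in Section \ref{s:adapted}. Let $\phi$ be non-adapted, and choose $\delta_1$ and then $s_0$ according to Proposition \ref{prop:near} and Lemma \ref{lem:far}. Then
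\begin{equation}\label{eq:Ms}
\sup_{s\le s_0}\|M_s\|_{[r]}\lesssim t^{-2/q}
\end{equation}
holds at $V_0,\dots,V_n$. It holds trivially at $(0,0)$ and $(1/2,0)$.

Suppose that $(h,h)$ is a vertex of $\NN(\phi^a)$. Then $V_n=(0,1/(2h))$. By Lemma \ref{lem:vertices} and (M1), the bound \eqref{eq:Ms} holds on all of $\PP$. For $r<\infty$ we sum in $s$ by (M4).

Otherwise $\nu(\phi)=0$, by our choice of $\psi$, and $r<\infty$ at every $V_l$. Now (M4) gives \eqref{eq:decay} at each $V_l$. Theorem \ref{thm:IMdecay} gives it at $(0,1/(2h))$, and it is trivial at $(0,0)$ and $(1/2,0)$. We conclude by Lemma \ref{lem:vertices} and (M1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The negative statements are Proposition \ref{prop:nec}. Let $(1/r,1/q)\in\PP$ be a point which is not excluded in the theorem. Then $q>2$, by \eqref{eq:principal}. Moreover \eqref{eq:decay} holds: we have just proved it for $r<\infty$, and for $r=\infty$ it follows from Theorem \ref{thm:IMdecay}.

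Let $R$ be the restriction operator in \eqref{eq:mixed}. Up to a constant,
\[
R^*Rf(\cdot,t)=\int e^{i(t-t')\phi(D)}\eta(D)f(\cdot,t')\dd t'.
\]
Hence
\[
\|R^*Rf(\cdot,t)\|_{r}\lesssim\int(1+|t-t'|)^{-2/q}\|f(\cdot,t')\|_{r'}\dd t'.
\]
The Hardy--Littlewood--Sobolev inequality, or the trivial bound if $q=\infty$, shows that $R^*R$ maps $L^{q'}_tL^{r'}_x$ to $L^q_tL^r_x$. This is equivalent to \eqref{eq:mixed}.
\end{proof}

\begin{proof}[Proof of the sharpness in Theorem \ref{thm:decay}]
Suppose that \eqref{eq:decay} holds with $2\le r<\infty$ at a point outside $\PP$. By (M3) we may replace $\eta$ by $|\eta|^2$. Since $1/q<1/2$ at all points of $\PP$ with this value of $r$, we may increase $q$ so that $q>2$ while staying outside $\PP$. The preceding argument then gives \eqref{eq:mixed}, which contradicts Proposition \ref{prop:nec}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:R}]
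For $q=r=p'$, condition \eqref{eq:proj} reads $(p'/2-m-1,\,p'/2)\in\NN^{\res}(\phi^a)$, that is, $p'\ge2h^{\res}(\phi)+2$. So Theorem \ref{thm:main} applies. In the example, $\NN(\phi^a)$ has the single vertex $(0,k)$, and $h^{\res}(\phi)=\max\{k-1,\,mk/(m+1)\}$.
\end{proof}

\end{document}
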